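# Exact controllability of ideal Boussinesq fluids by localized heating alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study an inviscid Boussinesq fluid in a closed 2D or 3D container, controlled only by heating and cooling in a small region. Without heat diffusion, velocity and temperature are globally exactly controllable in any time if and only if this region meets every component of the wall. With heat diffusion, global exact-null controllability holds if and only if it contains a non-horizontal piece of every component. The latter condition also characterizes the exact controllability of the Euler equations by a localized vertical force. In a vertical body of revolution, these statements are subject to the conservation of angular momentum. The main tool is a convex integration scheme that converges in $C^\infty$ and removes the horizontal components of a force exactly.

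**Mathematics Subject Classification:** 93B05, 35Q31, 35Q35, 76B75.

## 1 Introduction

Let $\Omega\subset\mathbb R^N$, $N=2$ or $3$, be a bounded connected open set of any topology, with $C^\infty$ boundary $\Gamma$ and outward normal $\mathbf n$. Let $\Gamma_1,\dots,\Gamma_L$ be the components of $\Gamma$, and let $\mathbf k=e_N$ be the vertical direction. The control region $\omega$ is a relatively open subset of $\overline\Omega$, so functions in $C_c^\infty(\omega)$ need not vanish on $\omega\cap\Gamma$. "Smooth" always means $C^\infty$ up to the boundary.

We consider the system

$$
\begin{cases}
y_t+(y\cdot\nabla)y+\nabla p=\theta\,\mathbf k,\quad \nabla\cdot y=0&\text{in }\Omega\times(0,T),\\
\theta_t+y\cdot\nabla\theta=\kappa\Delta\theta+h&\text{in }\Omega\times(0,T),\\
y\cdot\mathbf n=0&\text{on }\Gamma\times(0,T),\\
y(\cdot,0)=y_0,\quad\theta(\cdot,0)=\theta_0&\text{in }\Omega .
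\end{cases}\tag{1}
$$

Here:

- $y$, $p$ and $\theta$ are the velocity, pressure and temperature;
- $\kappa\ge0$ is the heat diffusion coefficient;
- $h$ is a heat source located in $\omega$.

No fluid crosses the wall, and no mechanical force is applied. We write $\mathcal X$ for the space of smooth divergence-free fields tangent to $\Gamma$.

Let $\mathcal K$ be the space of horizontal rigid motions, spanned by $e_1$ if $N=2$ and by $e_1,e_2,e_3\times x$ if $N=3$. Let $\mathcal K_0$ consist of those that are tangent to $\Gamma$. Then $\mathcal K_0=\{0\}$ unless $\Omega$ is a 3D body of revolution about a vertical axis, in which case $\dim\mathcal K_0=1$. No vertical force can change the angular momentum

$$J(y):=\Big(K\mapsto\int_\Omega y\cdot K\,dx\Big)\in\mathcal K_0^*.$$

For $\kappa=0$, we call (1) *globally exactly controllable* if the following problem always has a solution:

> *Given $T>0$, $y_0,y_1\in\mathcal X$ with $J(y_0)=J(y_1)$, and smooth $\theta_0,\theta_1$, find $h\in C_c^\infty(\omega\times(0,T))$ and a smooth solution of (1) with $y(T)=y_1$ and $\theta(T)=\theta_1$.*

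For $\kappa>0$, we impose $\theta=0$ on $\Gamma\setminus\omega$. The controls are then $h$ and the temperature of $\omega\cap\Gamma$. We call $(y_0,\theta_0)$ *compatible* if all the derivatives $\partial_t^j\theta(\cdot,0)$, $j\ge0$, computed from (1) with $h=0$, vanish on $\Gamma$. This holds, for instance, whenever $\theta_0\in C_c^\infty(\Omega)$. We call (1) *globally exact-null controllable* if the following problem always has a solution:

> *Given $T>0$, smooth compatible data $(y_0,\theta_0)$ with $y_0\in\mathcal X$, and $y_1\in\mathcal X$ with $J(y_1)=J(y_0)$, find $h\in C_c^\infty(\omega\times(0,T))$ and a smooth solution of (1) with $\theta=0$ on $\Gamma\setminus\omega$, $y(T)=y_1$ and $\theta(T)=0$.*

Coron [6] and Glass [13] proved exact controllability of the Euler equations by letting fluid through a part of the boundary that meets every component. Fernández-Cara, Santos and Souza [12] extended this to the Boussinesq system, controlling both the inflow and the temperature. For $\kappa>0$ they needed $\theta_0$ to be small, and they left the global problem open.

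Reducing the number of controls has mainly been studied for viscous fluids. Coron and Lissy [7] proved local null controllability of the 3D Navier–Stokes system with one scalar force, and global versions appeared recently in [16, 17, 20]. For the viscous Boussinesq system, global control through the temperature alone was proposed in [5]. Approximate controllability was obtained on the 2D torus [22] and in a channel [23]. The exact results in this list rely on parabolic smoothing and Carleman estimates for the velocity, which an ideal fluid lacks. We know of no earlier exact controllability result for an ideal fluid in a container with a single scalar control.

Our first main result shows that, under the geometric condition of Coron and Glass, a heat source suffices.

**Theorem 1.** *Let $\kappa=0$. System (1) is globally exactly controllable if and only if $\omega$ meets every $\Gamma_l$.*

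Its proof goes through the Euler equations with a vertical force,

$$y_t+(y\cdot\nabla)y+\nabla p=f\,\mathbf k,\qquad y(t)\in\mathcal X,\qquad f\in C_c^\infty(\omega\times(0,T)).\tag{2}$$

A solution of (2) solves (1) with $\theta=f$ and $h=f_t+y\cdot\nabla f-\kappa\Delta f$. The strategy is as follows.

- By the return method, we control the Euler equations with a vector force whose horizontal resultant and vertical torque vanish at all times.
- We modify the solution in $\omega$ so that the force becomes vertical to infinite order at the wall.
- We remove the remaining horizontal force by convex integration, without changing the flow outside $\omega$.
- If the heated part of a component $\Gamma_l$ is horizontal, (2) cannot change the circulations on $\Gamma_l$. We cancel them beforehand by carrying heated fluid along the wall.

The relevant condition for (2) is:

**(H)** *For every $l$, the set $\omega\cap\Gamma_l$ contains a point where $\mathbf n$ is not parallel to $\mathbf k$.*

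Theorem 1 will follow from two propositions.

**Proposition 1.** *Assume that $\omega$ meets every $\Gamma_l$. Let $T>0$ and let $y_0,y_1\in\mathcal X$ satisfy $J(y_0)=J(y_1)$. Assume that the traces of $y_0$ and $y_1$ are surface gradients on each $\Gamma_l$ for which the requirement in (H) fails. Then (2) has a smooth solution with $y(0)=y_0$ and $y(T)=y_1$.*

**Proposition 2.** *Assume that $\kappa=0$ and that $\omega$ meets every $\Gamma_l$. Let $y_0\in\mathcal X$ and let $\theta_0$ be smooth. For small $\varepsilon>0$, there are $h\in C_c^\infty(\omega\times(0,1))$ and a smooth solution of (1) on $[0,1]$, starting from $(\varepsilon y_0,\varepsilon^2\theta_0)$, such that $\theta=0$ near $t=1$ and the trace of $y(1)$ on $\Gamma$ is a surface gradient.*

Our second main result gives the global exact-null controllability asked for in [12], with thermal controls only.

**Theorem 2.** *Let $\kappa>0$. System (1) is globally exact-null controllable if and only if (H) holds.*

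Thus a heater that touches the wall only on a flat bottom suffices when $\kappa=0$ and $\Gamma$ is connected, but not when $\kappa>0$. We also obtain an inviscid, global counterpart of the Coron–Lissy theorem.

**Theorem 3.** *Condition (H) holds if and only if, for all $T>0$ and all $y_0,y_1\in\mathcal X$ with $J(y_0)=J(y_1)$, system (2) has a smooth solution going from $y_0$ to $y_1$.*

Unlike [12], we use distributed controls and $C^\infty$ data. We give no estimate of the cost.

Several ingredients have precedents. Eliminating fictitious controls is the method of [7] and of [2], where Gromov's inversion theorem handles small data. Potential return flows and the cutting of transported pieces come from [6, 8, 13]. Versions with one-forms, and statements close to Lemma 3, are in [16, 20]. The role of horizontal moments and of axisymmetric domains also appears in those two papers. The principal waves of Lemma 6 are used in [17, Proposition 3.2] for a parabolic iteration in time. Cancelling a stress by oscillations goes back to Nash and to [9], and repeated correction at one frequency scale is in the spirit of Källén [18].

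Section 2 contains preliminary results and the return trajectory. Section 3 deduces Theorems 1 and 3 from the propositions. Section 4 removes the horizontal force. Sections 5 and 6 prove Propositions 1 and 2, and Section 7 proves Theorem 2.

## 2 Preliminary results

A prime on a vector or on $\nabla$ denotes the horizontal part. We fix $\alpha=1/8$ and write $|\cdot|_s$ for the norm of $C^{s,\alpha}(\overline\Omega)$. The Leray projection is $P$. We identify vector fields with one-forms and set

$$L_um=(u\cdot\nabla)m+\sum_jm_j\nabla u_j .$$

We will use the Euler equations with a general force,

$$u_t+(u\cdot\nabla)u+\nabla p=g,\qquad u(t)\in\mathcal X.\tag{3}$$

Since $L_u\nabla\varphi=\nabla(u\cdot\nabla\varphi)$ and $L_uu=(u\cdot\nabla)u+\nabla|u|^2/2$, we have:

$$\text{if }u=Pm,\text{ then }u\text{ solves (3) with }g=(\partial_t+L_u)m.\tag{4}$$

If $\Phi$ is the flow of a solution of (3), Kelvin's theorem says that

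$$\Phi_t^*u(t)-u(0)-\int_0^t\Phi_s^*g(s)\,ds\quad\text{is exact.}\tag{5}$$

For any real $\lambda\neq0$, equation (3) is invariant under $(u,g)(t)\mapsto(\lambda u,\lambda^2g)(\lambda t)$. The same holds for (1) with $\kappa=0$, where $\theta$ scales like $g$. Also, every smooth tangent field on $\Gamma$ is the trace of an element of $\mathcal X$: take the curl of a suitable potential vanishing on $\Gamma$.

**Lemma 1.** *Let $u\in C([0,T];\mathcal X)$, let $m_t+L_um=0$ with $m(0)$ smooth, and put $v=Pm$. For $s\ge1$,*

$$|v(t)|_s\le C_s|v(0)|_s+C_s\int_0^t\big(|u|_1|v|_s+|u|_s|v|_1\big).$$

*Proof.* We have $v_t+PL_uv=0$, that is,

$$v_t+(u\cdot\nabla)v=(I-P)(u\cdot\nabla)v-P\sum_jv_j\nabla u_j .$$

The first term on the right is $\nabla\pi$, where $\Delta\pi=\sum\partial_iu_j\partial_jv_i$ and $\partial_{\mathbf n}\pi=-v\cdot(u\cdot\nabla)\mathbf n$. The second lies in $\mathcal X$, and its curl involves only first derivatives of $u$ and $v$. Schauder estimates bound both by $C_s(|u|_1|v|_s+|u|_s|v|_1)$. The usual transport estimate concludes. ∎

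Let $\mathbb S$ be the space of $(N-1)\times N$ matrices $R=(R^h\,|\,R^v)$ whose square block $R^h$ is symmetric. Divergences are taken row by row.

**Lemma 2.** *Let $U$ be bounded, open and star-shaped with respect to a ball. Let $G\in C^\infty(\mathbb R^N)$ be a horizontal field supported in $\overline U$, with $\int G\cdot K=0$ for all $K\in\mathcal K$. Then $G=\operatorname{div}R$ for an $\mathbb S$-valued $R\in C^\infty(\mathbb R^N)$ supported in $\overline U$, which depends linearly and continuously on $G$.*

*Proof.* The Bogovskiĭ operator solves the scalar divergence equation in this class for data of zero mean [10]. It gives rows $S_i$ with $\nabla\cdot S_i=G_i$, which settles $N=2$. If $N=3$, then $\int(S_{12}-S_{21})=\int(x_1G_2-x_2G_1)=0$, so $S_{12}-S_{21}=\nabla\cdot V$ with $V$ in the same class. Take the rows $S_1-\nabla\times(V_3,0,-V_1)$ and $S_2-\nabla\times(0,0,-V_2)$. ∎

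### 2.1 Balanced forces

Except in the proofs of necessity, we assume from now on that $\omega$ meets every $\Gamma_l$. Choose $x_l\in\omega\cap\Gamma_l$, if possible with $\mathbf n(x_l)$ not parallel to $\mathbf k$. We call the $l$-th patch *slanted* if this is possible, and *flat* otherwise.

Put $\omega_l=\overline\Omega\cap B(x_l,r)$ and $U_l=\omega_l\cap\Omega$. We take $r$ so small that:

- the sets $\overline\omega_l$ are disjoint and contained in $\omega$;
- $\overline\omega_l\cap\Gamma$ is nowhere horizontal in the slanted case, and lies in a horizontal hyperplane in the flat case;
- $U_l$ is star-shaped with respect to a ball $B_l\Subset U_l$.

Write $\omega_0=\bigcup\omega_l$ and $B=\bigcup B_l$. The moments $\mathfrak m(g)\in(\mathcal K^L)^*$ of a field $g$ are defined by

$$\langle\mathfrak m(g),(K_1,\dots,K_L)\rangle=\sum_l\int_{U_l}g\cdot K_l .$$

A force is *balanced* if its moments vanish at all times.

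Let $\mathcal M=C_c^\infty(B;\mathbb R^N)$ and $\mathcal M_0=\mathcal M\cap\ker\mathfrak m$. For $m\in\mathcal M$ we have $Pm=m-\nabla\varphi_m$, where $\Delta\varphi_m=\nabla\cdot m$ and $\partial_{\mathbf n}\varphi_m=0$. Define the quadratic map

$$Q(m)=\mathfrak m(L_{Pm}m).$$

For $v=Pm$ we have $L_vm=(v\cdot\nabla)v-\nabla|v|^2/2+\nabla(v\cdot m)$. Hence

$$\int_\Omega L_vm\cdot K=-\frac12\int_\Gamma|\nabla_\Gamma\varphi_m|^2\,K\cdot\mathbf n\qquad(K\in\mathcal K).\tag{6}$$

So $Q$ takes values in the annihilator $E$ of the diagonal $\{(K,\dots,K):K\in\mathcal K_0\}$.

**Lemma 3.**

1. *For each $l$, the functions $\varphi_m|_\Gamma+\mathrm{const}$, $m\in C_c^\infty(B_l;\mathbb R^N)$, are dense in $C^\infty(\Gamma)$.*
2. *At any point of $\Gamma$, the functions $\varphi_m|_\Gamma+\mathrm{const}$, $m\in\mathcal M_0$, realize every jet of finite order.*
3. *At any $x\in\Omega\setminus\overline B$, the vectors $Pm(x)$, $m\in\mathcal M_0$, fill $\mathbb R^N$.*

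*Proof.* Let $\Lambda$ be a distribution on $\Gamma$ annihilating constants, and let $H$ be harmonic with $\partial_{\mathbf n}H=\Lambda$ in the sense of [21]. Green's formula gives $\langle\Lambda,\varphi_m\rangle=\int\nabla H\cdot m$.

If this vanishes for all $m$ supported in $B_l$, then $H$ is constant and $\Lambda=0$. This proves 1.

If it vanishes on $\mathcal M_0$, then $\nabla H$ coincides on $B_1$ with an element of $\mathcal K$, which must be a constant vector. Thus $H$ is affine and $\Lambda$ is smooth. If $\Lambda$ is supported at a point, it is therefore zero. This proves 2.

Finally, for $e\ne0$, the Neumann function gives $e\cdot Pm(x)=\int\nabla H\cdot m$, where $H$ is harmonic in $\Omega\setminus\{x\}$ and singular at $x$. Such an $H$ is not affine on $B_1$. This proves 3. ∎

**Lemma 4.** *$Q(W)=E$ for every subspace $W\subset\mathcal M$ of finite codimension.*

*Proof.* We first show that $Q(W)$ generates $E$ as a convex cone. Otherwise some $\mathbf K=(K_l)$ outside the above diagonal satisfies $Q_{\mathbf K}:=\langle Q,\mathbf K\rangle\ge0$ on $W$.

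Suppose that $K_l\cdot\mathbf n>0$ on an open part of $\Gamma$. By (6) and Lemma 3, $Q_{\mathbf K}$ is then negative definite on subspaces of $C_c^\infty(B_l;\mathbb R^N)$ of arbitrarily large dimension. This is impossible. Since $\int_\Gamma K_l\cdot\mathbf n=0$, it follows that every $K_l$ belongs to $\mathcal K_0$.

After renumbering and subtracting a diagonal element, we may assume $K_1\neq0=K_2$. For $m_i$ supported in $B_i$, formula (6) and an integration by parts give

$$Q_{\mathbf K}(m_1+m_2)=\int L_{Pm_2}m_1\cdot K_1=-\int m_1\cdot\nabla(K_1\cdot\nabla\varphi_{m_2}).$$

This bilinear expression is nonnegative for $m_1,m_2\in W$, so it vanishes there and has finite rank. Thus, for $m_2$ in a subspace of finite codimension, the harmonic function $K_1\cdot\nabla\varphi_{m_2}$ is constant on $B_1$, and hence on $\Gamma$. By Lemma 3, the operator $K_1\cdot\nabla_\Gamma$ then has finite rank, which is absurd.

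We finish with Bárány's argument [3]; see [1] for related results on quadratic maps. Let $d=\dim E$. Choose successively finite sets $C_1,\dots,C_d\subset W$, mutually orthogonal for the polar form of $Q$, such that each $Q(C_i)$ generates $E$ as a cone. Given $e\in E$, choose $m_i\in C_i$ minimizing the distance from $e$ to the cone generated by the $Q(m_i)$.

Suppose the nearest point $e_*$ differs from $e$. Then $e_*$ is a nonnegative combination of generators orthogonal to $e-e_*$, and at most $d-1$ of them are needed. Replacing an unused $m_i$ by an $m\in C_i$ with $Q(m)\cdot(e-e_*)>0$ decreases the distance, a contradiction. Hence $e=\sum t_iQ(m_i)=Q(\sum\sqrt{t_i}\,m_i)$ with $t_i\ge0$. ∎

Call $m$ *neutral* if $m\in\mathcal M_0$ and $Q(m)=0$. *Parts 2 and 3 of Lemma 3 remain true for neutral fields.* Indeed, given $m\in\mathcal M_0$, Lemma 4 provides $\tilde m\in\mathcal M_0$ that is $Q$-orthogonal to $m$, does not affect the jet or value in question, and satisfies $Q(\tilde m)=-Q(m)$.

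### 2.2 Construction of a trajectory

Let $u(t)\in\mathcal X$ be a smooth family. We define when a point of $(\omega_l\cap\Gamma)\times(0,T)$ is *regular for $u$*.

- **Slanted patch, $N=2$.** Every point is regular.
- **Slanted patch, $N=3$.** Put $\nu=-\mathbf n$, $\tau=\mathbf k\times\nu/|\mathbf k\times\nu|$ and $\sigma=\nu\times\tau$. Define
$$\mathfrak b=\tau\cdot\big((u\cdot\nabla)\sigma+(\sigma\cdot\nabla)u\big),\qquad\mathfrak c=\tau\cdot(\sigma\cdot\nabla)\sigma .$$
The point is regular if $\mathfrak b\neq0$.
- **Flat patch.** Let $V$ be the trace of $u$, and put $\delta=\nabla'\cdot V$ and $D=\partial_t+V\cdot\nabla'$. The point is regular if $\nabla'\delta$ and $\nabla'D\delta$ span $\mathbb R^{N-1}$.

Regularity is an open condition and is invariant under time scaling.

**Lemma 5.** *There is $\bar m\in C_c^\infty(B\times(0,1);\mathbb R^N)$, neutral at each time, such that $\bar u=P\bar m$ and its flow $\bar\Phi$ have the following properties.*

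1. *For every $a\in\overline\Omega$, there is $t\in(0,1)$ with $\bar\Phi_t(a)\in\omega_0$. If $a\in\Gamma$, one can choose $t$ so that $(\bar\Phi_t(a),t)$ is regular for $\bar u$.*
2. *For every $a\in\Gamma$, there are $\beta_1,\dots,\beta_{N-1}\in C_c^\infty(0,1)$ such that $\bar\Phi_t(a)\in\omega_0$ for $t\in\operatorname{supp}\beta_j'$ and the functions*
$$\bar Z_j=\int_0^1\beta_j(t)\,\mathbf k\cdot\bar\Phi_t|_\Gamma\,dt$$
*have independent differentials at $a$.*

*Proof.* We use finite sums $\sum a_i(t)m_i$, where the $m_i$ are neutral and the $a_i\in C_c^\infty(\mathbb R)$ have disjoint supports. They realize every element of the group $\mathcal G$ generated by the flows of the fields $Pm$, $m$ neutral.

These fields span the tangent space at every point of $\Gamma$ and of $\Omega\setminus\overline B$. So $\mathcal G$ is transitive on each $\Gamma_l$. An orbit in $\Omega$ that avoided $\omega_0$ would be open and closed in $\Omega$, so no such orbit exists.

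To obtain 1 for $a\in\Gamma_l$, bring $a$ to $x_l$. Then apply a neutral field whose trace is $\nabla_\Gamma\psi$, with the following jet of $\psi$ at $x_l$.

- In the slanted 3D case, take $\nabla_\Gamma\psi=0$ and $\nabla^2_\Gamma\psi(\tau,\sigma)=1$.
- In the flat case, with origin at $x_l$ and coordinates $(s_1,s_2)$ on the wall, take the 4-jet of $s_1^3/6+s_1s_2$, or of $s_1^3/6$ if $N=2$. Then $\nabla'\Delta'\psi=e_1$ at the origin and, if $N=3$, $\nabla'(\nabla'\psi\cdot\nabla'\Delta'\psi)=e_2$.

The particle stays at $x_l$, and this point is regular while the time coefficient is nonzero.

To obtain 2, choose $x_*\in\Gamma_l$ where $dx_N|_\Gamma\ne0$, and $G_1\in\mathcal G$ with $G_1(a)=x_*$. If $N=3$, let $G_2$ be $G_1$ followed by a neutral flow that fixes $x_*$ and moves the line $\mathbb R\,dx_N\subset T^*_{x_*}\Gamma$. A suitable 2-jet of $\psi$ achieves this. The functions $\mathbf k\cdot G_j|_\Gamma$ then have independent differentials at $a$.

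For each $j$, perform the following excursion. Bring $a$ to $x_l$ and pause while $\beta_j$ rises from $0$ to $1$. Continue until the flow map is $G_j$, and wait for a time $S$. Then retrace the motion, letting $\beta_j$ fall to $0$ while the particle is at $x_l$. We get $\bar Z_j=S\,\mathbf k\cdot G_j$ plus a function independent of $S$. For large $S$ the differentials are independent.

Each of these motions works for all points near $a$, and can be made to end at the identity by retracing it. We concatenate finitely many of them, by compactness, and rescale time. ∎

By (4), $\bar u$ solves (3) with a balanced force supported in $B\times(0,1)$.

## 3 Proof of Theorems 1 and 3

**Necessity.** If $\kappa=0$ and $\omega$ misses $\Gamma_l$, the temperature is merely transported on $\Gamma_l$. It cannot go from $0$ to $1$ there.

Suppose now that (H) fails on $\Gamma_l$. Then the force in (2) has no tangential component on $\Gamma_l$. The same is true of $\theta\mathbf k$ when $\kappa>0$, because $\theta=0$ on $\Gamma\setminus\omega$. By (5), a fluid starting from rest keeps zero circulation along every closed curve in $\Gamma_l$.

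However, some $y_1\in\mathcal X$ has nonzero circulation along such a curve. Adding a compactly supported field, we can arrange $J(y_1)=0$. This proves necessity in Theorems 1, 2 and 3.

**Sufficiency.** For Theorem 3, this is Proposition 1.

For Theorem 1, apply Proposition 2 to $(y_0,\theta_0)$ and to $(-y_1,\theta_1)$, with the same $\varepsilon<T/2$. Rescale time by $1/\varepsilon$ in the first solution and by $-1/\varepsilon$ in the second. This gives solutions on $[0,\varepsilon]$ and $[T-\varepsilon,T]$ with the required initial and final values.

Near $t=\varepsilon$ and $t=T-\varepsilon$ their temperatures vanish. At these two times their velocities have gradient traces and the same value of $J$. Join them by Proposition 1, with $\theta=f$. On both sides of each junction we have smooth solutions of the unforced Euler equations with the same value at the junction. All time derivatives therefore match. ∎

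## 4 Removing the horizontal force

**Proposition 3.** *Let $u$ be a smooth solution of (3) with a balanced force $g\in C_c^\infty(\omega_0\times(0,T))$. Put $\Sigma=\operatorname{supp}g\cap(\Gamma\times(0,T))$. Assume that:*

- *every point of $\Sigma$ is regular for $u$;*
- *on slanted 3D patches, $4|\mathfrak c\,g\cdot\tau|<\mathfrak b^2$ on $\Sigma$;*
- *on flat patches, $g=0$ on the wall and $\nabla'V$ is symmetric.*

*Then (2) has a smooth solution with $y=u$ and $f=0$ outside $\overline\omega_0\times[t_1,t_2]$, for some $0<t_1<t_2<T$. If $\Sigma$ is empty, one also has $y=u$ and $f=0$ on $\Gamma$.*

### 4.1 The interior construction

In this subsection, functions are defined on $\mathbb R^{N+1}$ and $\|\cdot\|_k$ is the space-time $C^k$ norm. Put

$$\mathcal E_u(w,q)=\partial_tw'+\operatorname{div}(u'\otimes w+w'\otimes u+w'\otimes w)+\nabla'q .$$

This is the change in the horizontal force when $w$ is added to the velocity and $q$ to the pressure. The tensor in parentheses takes values in $\mathbb S$, and

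$$\mathcal E_u(w+\tilde w,q+\tilde q)=\mathcal E_u(w,q)+\mathcal E_{u+w}(\tilde w,\tilde q).$$

**Lemma 6.** *Let $0\le n<n_*$ be integers and let $0<\varepsilon\le1$. Let $u$ and $R$ be smooth, with $R$ compactly supported and $\mathbb S$-valued. Assume that $\|u\|_k\le D_k$ and $\|R\|_k\le D_k\varepsilon^n$ for all $k$. Then there are smooth $w$, $q$ and an $\mathbb S$-valued $R^+$, supported within distance $1$ of $\operatorname{supp}R$, such that*

$$\nabla\cdot w=0,\qquad\mathcal E_u(w,q)+\operatorname{div}R=\operatorname{div}R^+,$$

$$\|w\|_k+\varepsilon\|q\|_k\le C_k\varepsilon^{n/2-2k},\qquad\|R^+\|_k\le C_k\varepsilon^{n_*-2k}.$$

*The constants $C_k$ depend only on $k$, $n$, $n_*$ and the sequence $(D_j)$.*

*Proof.* **Step 1: phases.** Let $\eta_1,\dots,\eta_I$ be the numbers $\pm1$ if $N=2$, and five equally spaced unit vectors of $\mathbb R^2$ if $N=3$. The matrices

$$E_j=(\eta_j\otimes\eta_j\,|\,-\eta_j)$$

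form a basis of $\mathbb S$, and their sum is a multiple of $(\mathrm{Id}\,|\,0)$. For $N=3$, this follows from the interpolation of trigonometric polynomials of degree two at five points.

Extend $\eta_j$ and $E_j$ periodically in $j$. Fix rationally independent numbers $\gamma_1,\gamma_2,\dots$, and set

$$\vartheta_j=\gamma_j\big(\varepsilon^{-2}t+\varepsilon^{-1}(\eta_j\cdot x'+x_N)\big).$$

We work with finite real sums $\sum c_\vartheta(x,t)e^{i\vartheta}$, where $\vartheta$ runs over integer combinations of the $\vartheta_j$. The term with $\vartheta=0$ is the *mean*. A sum has *order $r$* if $\|c_\vartheta\|_k\le C_k\varepsilon^r$ for all $k$ and $\vartheta$. Its $C^k$ norm is then at most $C_k\varepsilon^{r-2k}$. The set of combinations that occur will depend only on $n$ and $n_*$.

**Step 2: oscillating stresses.** For a horizontal field $A$, the field $w[A]=(\partial_NA,-\nabla'\cdot A)$ is divergence-free. For a symmetric horizontal matrix $Y$,

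$$\partial_t\,w[A+\operatorname{div}'Y]'=\operatorname{div}(\partial_t\partial_NY\,|\,\partial_tA).$$

A nonzero combination $\vartheta$ satisfies $\partial_t\vartheta=\gamma\varepsilon^{-2}$ and $\partial_N\vartheta=\gamma\varepsilon^{-1}$ for some $\gamma\neq0$. Given a term $(F^h|F^v)e^{i\vartheta}$ of order $r$, take

$$A=i\gamma^{-1}\varepsilon^2F^ve^{i\vartheta},\qquad Y=\gamma^{-2}\varepsilon^3F^he^{i\vartheta}.\tag{7}$$

The resulting velocity has order $r+1$. Its time derivative cancels the given stress up to a stress of order $r+1$ with the same phase. Supports do not grow.

**Step 3: mean stresses.** We prove by induction on $r=n,\dots,n_*$ that there are sums $w$ and $q$, of orders $n/2$ and $n/2-1$, with $\nabla\cdot w=0$ and

$$\mathcal E_u(w,q)+\operatorname{div}R=\operatorname{div}(S+S^\sharp).$$

Here $S$ is a pure mean of order $r$, and $S^\sharp$ has order $n_*$. All supports lie within distance $(r-n)/n_*$ of $\operatorname{supp}R$. For $r=n$, take $S=R$.

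Assume the claim for $r$. The field $v=u+w$ has order $0$. Take the next $I$ unused phases and call them *new*. Write $S=\varepsilon^r\sum s_jE_j$, summing over the new indices, and put $\bar s=1+\max_j\|s_j\|_0$. Let $\chi$ equal $1$ on $\operatorname{supp}S$ and be supported within distance $1/n_*$ of it, with derivative bounds depending only on $n_*$. Set

$$a_j=\varepsilon^{r/2}\chi\sqrt{2(\bar s-s_j)},\qquad\psi=-\varepsilon^2\sum_j\gamma_j^{-2}a_j\cos\vartheta_j,$$

$$w_0=w[\nabla'\psi],\qquad q_0=-\partial_t\partial_N\psi .$$

Then $\partial_tw_0'+\nabla'q_0=0$. Up to order $r/2+1$, the field $w_0$ equals $\sum_ja_j\cos\vartheta_j\,(\eta_j,-1)$. Up to order $r+1$, the mean of $w_0'\otimes w_0$ is therefore

$$\tfrac12\sum_ja_j^2E_j=\varepsilon^r\chi^2\bar s\sum_jE_j-S .$$

The first term on the right is absorbed by a pressure of order $r$. The products of $v$ and $w_0$ have zero mean. So, after adding $w_0$, the mean stress has order $r+1$.

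Let $\mathcal C_s$ be the class of sums in which the terms involving a new phase have order $r/2+s$ and all other terms have order $r+s$. Then

$$v\,\mathcal C_s\subset\mathcal C_s,\qquad\mathcal C_0\,\mathcal C_s\subset\mathcal C_s .$$

Both $w_0$ and the present stress, with $S^\sharp$ set aside, belong to $\mathcal C_0$.

If the oscillating part of the stress belongs to $\mathcal C_s$, we cancel it by (7) with a velocity in $\mathcal C_{s+1}$. By the two inclusions, every error so created belongs to $\mathcal C_{s+1}$. In particular, the mean of these errors has order $r+1$. After $n_*$ repetitions the oscillating part has order $n_*$, and we add it to $S^\sharp$. This completes the induction.

For $r=n_*$, take $R^+=S+S^\sharp$. ∎

**Lemma 7.** *Let $\mathcal U\subset\mathbb R^{N+1}$ be bounded and open. Let $\mathcal F$ be the class of smooth functions that vanish, with all their derivatives, outside $\mathcal U$. For every smooth compactly supported $u$ and every $\mathbb S$-valued $R\in\mathcal F$, there are $w,q\in\mathcal F$ with*

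$$\nabla\cdot w=0,\qquad\mathcal E_u(w,q)+\operatorname{div}R=0 .$$

*Proof.* For a triple $(u,R,\lambda)$ with $R\in\mathcal F$, put

$$X_k=\lambda^{-k-1}(\|u\|_k+\|R\|_k).$$

For $n\ge0$, let $n_*=6n+6$. We say that the triple has *level $n$* if

$$\lambda\ge\Lambda_n,\qquad\|R\|_0\le\lambda^{2-n},\qquad X_0\le1,\qquad X_{n_*}\le1 .$$

The numbers $\Lambda_n\ge2$ are fixed below. The given pair has level $0$ when $\lambda$ is large. All constants in this proof depend only on $n$ and $k$.

**One step at level $n$.** Put $\ell=\lambda^{-2}$. Let $\rho_\ell$ be a space-time mollifier supported in the ball of radius $\ell$, with vanishing moments of orders $1,\dots,n_*$. Let $d$ be the distance to the complement of $\mathcal U$. Define

$$\tilde u=\rho_\ell*u,\qquad\tilde R=\rho_\ell*(1_{\{d>3\ell\}}R).$$

Taylor's formula gives $|R|\le Cd^{n_*}\|R\|_{n_*}$. Hence

$$\|u-\tilde u\|_0+\|R-\tilde R\|_0\le C\ell^{n_*}\lambda^{n_*+1}=C\lambda^{1-n_*}.$$

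Now measure length in units of $\ell$, time in units of $\ell/\lambda$, velocity in units of $\lambda$, and pressure and stress in units of $\lambda^2$. The equation keeps its form. In these units $(\tilde u,\tilde R)$ satisfies the hypotheses of Lemma 6 with $\varepsilon=1/\lambda$, and the $D_k$ depend only on $n$ and $k$.

In the original units, we obtain $w$, $q$ and $R^+$ supported in $\{d\ge\ell\}$, with

$$\|w\|_k+\lambda^{-2}\|q\|_k\le C\lambda^{1-n/2+5k},\qquad\|R^+\|_k\le C\lambda^{2-n_*+5k}.\tag{8}$$

The next triple is $(u+w,R^{\rm new},\lambda^6)$, where

$$R^{\rm new}=R^++R-\tilde R+(u-\tilde u)'\otimes w+w'\otimes(u-\tilde u)\in\mathcal F.$$

It satisfies $\mathcal E_u(w,q)+\operatorname{div}R=\operatorname{div}R^{\rm new}$. The preceding bounds and the product estimate $\|ab\|_k\le C(\|a\|_k\|b\|_0+\|a\|_0\|b\|_k)$ give

$$\|R^{\rm new}\|_0\le C\lambda^{2-n_*},$$

$$\|u+w\|_k+\|R^{\rm new}\|_k\le C\lambda(\|u\|_k+\|R\|_k)+C\lambda^{2+5k}\quad\text{for all }k .$$

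If $\Lambda_n$ is large, it follows that

$$\|R^{\rm new}\|_0\le(\lambda^6)^{2-(n+1)},\qquad X_k^{\rm new}\le C_{n,k}\lambda^{-4}(X_k+1)\quad\text{for all }k,\tag{9}$$

and that the new triple again has level $n$. We also take $\Lambda_n$ so large that (8) gives

$$\|w\|_k+\|q\|_k\le\lambda^{-1}\quad\text{whenever }10k+10\le n.\tag{10}$$

**Iteration.** If we keep applying the step at level $n$, then $\lambda\to\infty$ and, by (9), $X_k\to0$ for every $k$. So the triple reaches level $n+1$ after finitely many steps. We then switch to that level and continue.

Thus $n\to\infty$ along the iteration. By (10), the series of all velocity and pressure increments converge in every $C^k$, and their sums belong to $\mathcal F$. Since the stresses tend to zero uniformly, these sums solve the equation. ∎

### 4.2 The wall: proof of Proposition 3

We first modify $(u,p)$ so that the horizontal part of the force

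$$G=u_t+(u\cdot\nabla)u+\nabla p$$

vanishes to infinite order on $\Gamma$. We proceed order by order in the distance $d$ to $\Gamma$. Functions on the wall are extended as constants along normals. At every order, the Taylor coefficients of $G$ and of the corrections vanish outside $\Sigma$.

**Slanted patches.** Suppose that $G'=O(d^j)$, with $j\ge0$.

If $N=3$, write $G\cdot\tau=rd^j+O(d^{j+1})$ and add to $u$ the field

$$w=\nabla\times\Big(\frac{a\,d^{j+1}}{j+1}\,\tau\Big)=a\,d^j\sigma+O(d^{j+1}).$$

We have $\sigma\cdot\tau=0$ and $u\cdot\nabla d=O(d)$. Hence $G'$ is still $O(d^j)$, and no derivative of $a$ enters the new coefficient of $d^j$ in $G\cdot\tau$. This coefficient is

$$r+\mathfrak ba+\mathfrak ca^2\quad(j=0),\qquad r+\mathfrak ba\quad(j\ge1),$$

where $\mathfrak b$ is computed from the current velocity. For $j=0$, we make it vanish by taking

$$a=\frac{-2r}{\mathfrak b\,\big(1+\sqrt{1-4\mathfrak cr/\mathfrak b^2}\big)}.$$

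This changes $\mathfrak b$ into $\mathfrak b+2\mathfrak ca=\mathfrak b\sqrt{1-4\mathfrak cr/\mathfrak b^2}$, which is nonzero on $\Sigma$. Later corrections do not change it, so for $j\ge1$ we can take $a=-r/\mathfrak b$.

In either dimension, the remaining coefficient of $d^j$ in $G'$ is parallel to $\mathbf n'\neq0$. A pressure of the form $q\,d^{j+1}$ removes it. Thus $G'=O(d^{j+1})$.

**Flat patches.** Let $z$ be the vertical coordinate measured from the wall, so that $u_N=-z\delta+O(z^2)$. By hypothesis $G'=O(z)$. Suppose that $G'=rz^j+O(z^{j+1})$, with $j\ge1$.

Add the velocity $w[z^{j+1}W/(j+1)]$ and the pressure $z^jq$, where $W$ and $q$ depend on $(x',t)$. The trace $V$ is unchanged, and $r$ becomes $r+\mathcal LW+\nabla'q$, where

$$\mathcal LW=DW+(W\cdot\nabla')V-j\delta W .$$

Since $\nabla'V$ is symmetric, $D\nabla'\varphi+(\nabla'\varphi\cdot\nabla')V=\nabla'D\varphi$ for every $\varphi$. For $W=\nabla'\varphi+\psi\nabla'\delta$ we therefore get

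$$\mathcal LW=\nabla'(D\varphi-j\delta\varphi)+(j\varphi+D\psi-j\delta\psi)\nabla'\delta+\psi\nabla'D\delta .$$

By regularity, $r=r_1\nabla'\delta+r_2\nabla'D\delta$ with smooth $r_1,r_2$ vanishing outside $\Sigma$. The choice

$$\psi=-r_2,\qquad\varphi=-\frac{r_1+D\psi-j\delta\psi}{j},\qquad q=j\delta\varphi-D\varphi$$

gives $G'=O(z^{j+1})$.

**Conclusion.** In both cases the velocity corrections are curls of potentials that vanish on $\Gamma$, and the pressure corrections vanish on $\Gamma$. Borel's lemma gives a potential $A$ and a pressure, compactly supported in $\omega_0\times(0,T)$, with the Taylor series just constructed. If $N=3$, we add to $A$ terms supported in the $B_l$ so that $\int_{U_l}A_3=0$ for all $l$ and $t$.

The corrected velocity $u_1=u+\nabla\times A$ belongs to $\mathcal X$, and its force $G$ is still balanced. Indeed, the added stress is symmetric with zero normal trace, the added pressure vanishes on $\Gamma$, and

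$$\int_{U_l}(\nabla\times A)\cdot K=\int_{U_l}A\cdot\nabla\times K=0\qquad(K\in\mathcal K).$$

The extension of $G'$ by zero is now smooth on $\mathbb R^{N+1}$. Lemma 2, applied in each $U_l$, gives $G'=\operatorname{div}R$ with $R\in\mathcal F$, where $\mathcal U=(\bigcup U_l)\times(t_1,t_2)$ for suitable $t_1,t_2$. Apply Lemma 7 to a smooth compactly supported extension of $u_1$, and put $y=u_1+w$. The force of $y$ is vertical and supported in $\overline\omega_0\times[t_1,t_2]$.

If $\Sigma$ is empty, no wall correction is needed, and $w$ and $q$ vanish to infinite order on $\Gamma$. This gives the last assertion. ∎

Applied to $\bar u$, Proposition 3 gives a solution $(\bar y,\bar f)$ of (2) on $[0,1]$ that vanishes near $t=0$ and $t=1$. It satisfies $\bar y=\bar u$ and $\bar f=0$ on $\Gamma$. Moreover, *every trajectory of $\bar y$ visits $\omega$ at some time in $(0,1)$*. Otherwise it would also be a trajectory of $\bar u$, contradicting Lemma 5.

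## 5 Proof of Proposition 1

Fix a linear right inverse $\mu:(\mathcal K^L)^*\to\mathcal M$ of $\mathfrak m$. We construct a solution to which Proposition 3 applies.

**Step 1: reduction to a finite-dimensional family of states.** By hypothesis, we can choose $m_0=y_0-\nabla\varphi_0$ vanishing on each $\Gamma_l$ whose patch is flat.

Lemma 5 provides a finite partition of unity $(\chi_i)$ on $\overline\Omega$ and smooth functions $\beta_i(t)$, equal to $1$ near $t=0$ and to $0$ near $t=1$, with the following property. For $t\in\operatorname{supp}\beta_i'$, the set $\bar\Phi_t(\operatorname{supp}\chi_i)$ lies in $\omega_0$, and its points on $\Gamma$ are regular for $\bar u$ at time $t$.

Given $u\in C([0,1];\mathcal X)$, solve the linear problems

$$\partial_tm_i+L_um_i=0,\qquad m_i(0)=\varepsilon\chi_im_0,$$

$$\dot c+\mathfrak m\big(L_u(\bar m+\mu c)\big)+\sum_i\beta_i'\,\mathfrak m(m_i)=0,\qquad c(0)=0 .$$

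Set

$$F(u)=P\Big(\bar m+\mu c+\sum_i\beta_im_i\Big).$$

Suppose that $|u-\bar u|_1\le1$ on $[0,1]$. Then $m_i=O(\varepsilon)$ uniformly. Since $\mathfrak m(L_{\bar u}\bar m)=0$, Gronwall's lemma and Lemma 1 give

$$|c(t)|\le C\Big(\varepsilon+\int_0^t|u-\bar u|_1\Big),\qquad|Pm_i(t)|_s\le C_s\varepsilon\Big(1+\int_0^t|u-\bar u|_s\Big).$$

Therefore

$$|F(u)(t)-\bar u(t)|_s\le C_s\Big(\varepsilon+\int_0^t|u-\bar u|_s\Big)\qquad(s\ge1).$$

If $C_1e^{C_1}\varepsilon\le1$, the continuous map $F$ thus preserves the closed convex set

$$\big\{u:\ |u(t)-\bar u(t)|_s\le C_s\varepsilon e^{C_st}\ \text{ for all }s\ge1,\ t\in[0,1]\big\}.$$

On this set, the equations show that $\partial_t(F(u)-\bar u)=O(\varepsilon)$ in every spatial norm. So the image is relatively compact in the Fréchet space $C([0,1];\mathcal X)$. The Schauder–Tychonoff theorem gives a fixed point $u$, and the equations show that it is also smooth in time.

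By (4), $u$ solves (3) with $u(0)=\varepsilon y_0$ and

$$g=(\partial_t+L_u)(\bar m+\mu c)+\sum_i\beta_i'm_i .$$

The equation for $c$ says that $g$ is balanced. Near $t=0$ we have $g=0$. Near $t=1$ we have $u=P\mu c$ and

$$\dot c+Q(\mu c)=0.\tag{11}$$

For small $\varepsilon$, the force is supported in $\omega_0$, and the points of its support on $\Gamma$ are regular for $u$. On slanted 3D patches, $|\mathfrak b|$ is bounded below at these points while $g=O(\varepsilon)$. If the $l$-th patch is flat, all the $m_i$ vanish on $\Gamma_l$. There, $g=0$ and the trace of $u$ is a gradient. The wall conditions of Proposition 3 are thus satisfied.

**Step 2: joining the two ends.** Carry out Step 1 for $y_0$ and for $-y_1$, with $\varepsilon<T/2$, and rescale time as in Section 3. We obtain solutions on $[0,\varepsilon]$ and $[T-\varepsilon,T]$. The wall conditions and equation (11) are invariant under this scaling.

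Near $t=\varepsilon$ and $t=T-\varepsilon$, these solutions have the form $P\mu c$. For $K\in\mathcal K_0$,

$$\langle c,(K,\dots,K)\rangle=\int_\Omega P\mu c\cdot K,$$

and a balanced force conserves this quantity. Since $J(y_0)=J(y_1)$, the two curves $c$ lie in the same translate of $E$. Join them by a smooth curve $c$ in this translate, satisfying (11) near both ends of $[\varepsilon,T-\varepsilon]$.

In a basis $(\epsilon_i)$ of $E$, write

$$-\dot c-Q(\mu c)=\sum_iz_i(t)\epsilon_i,\qquad z_i\in C_c^\infty(\varepsilon,T-\varepsilon).$$

Choose $\rho\in C_c^\infty(\varepsilon,T-\varepsilon)$ equal to $1$ on the supports of the $z_i$. By Lemma 4, there are $n_i^\pm\in\mathcal M_0$ with $Q(n_i^\pm)=\pm\epsilon_i$ that are $Q$-orthogonal to each other and to the range of $\mu$. Put

$$m=\mu c+\frac12\sum_i\big[(\rho+z_i)n_i^++(\rho-z_i)n_i^-\big].$$

Then $\mathfrak m(m)=c$ and $Q(m)=Q(\mu c)+\sum\rho z_i\epsilon_i=-\dot c$. By (4), $Pm$ solves (3) with a balanced force supported in $B$.

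The three pieces form a smooth solution from $y_0$ to $y_1$ that satisfies the hypotheses of Proposition 3. That proposition completes the proof. ∎

## 6 Proof of Proposition 2

In this section $\bar\Phi$ is the flow of $\bar y$. On $\Gamma$ it coincides with the flow of $\bar u$.

**Step 1: a temperature prescribed along particles.** We choose two finite families of pairs $(\chi_j,\beta_j)$, with $\chi_j\in C^\infty(\overline\Omega)$ and $\beta_j\in C^\infty([0,1])$, such that

$$\bar\Phi_t(\operatorname{supp}\chi_j)\subset\omega\qquad\text{for }t\in\operatorname{supp}\beta_j'.\tag{12}$$

For $j\in I_0$, the $\chi_j$ form a partition of unity, and $\beta_j$ equals $1$ near $t=0$ and $0$ near $t=1$.

For $j\in I_1$, the $\beta_j\in C_c^\infty(0,1)$ come from part 2 of Lemma 5. Using dual frames and a partition of unity on $\Gamma$, we obtain smooth tangent fields $Y_j$ and cutoffs $\chi_j$, equal to $1$ on $\operatorname{supp}Y_j$, such that

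$$\sum_{j\in I_1}\varpi(Y_j)\,d\bar Z_j=\varpi\qquad\text{for every one-form }\varpi\text{ on }\Gamma.\tag{13}$$

Our unknown is a one-form $\varpi\in H^{5/2}(\Gamma)$. Let $\mathcal H$ denote harmonic extension, and put

$$\xi_j=\varepsilon^2\chi_j\theta_0\quad(j\in I_0),\qquad\xi_j=\chi_j\,\mathcal H(\varpi(Y_j))\quad(j\in I_1).$$

Consider the Euler equations with initial velocity $\varepsilon y_0$, flow $\Phi$, and force $\theta\mathbf k$, where

$$\theta=\bar f+\sum_j\beta_j(t)\,\xi_j\circ\Phi_t^{-1}.\tag{14}$$

We use the theorem of Ebin and Marsden [11]. On the manifold of volume-preserving $H^3$ diffeomorphisms of $\overline\Omega$, the Euler spray and the map $(\Phi,W)\mapsto P(W\circ\Phi^{-1})\circ\Phi$, $W\in H^3$, are smooth. Our problem is therefore a smooth ordinary differential equation on the tangent bundle of this manifold.

For $(\varepsilon,\varpi)=(0,0)$ its solution is $\bar\Phi$. For small $(\varepsilon,\varpi)$ the solution thus exists on $[0,1]$ and depends smoothly on these parameters. So do the functions

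$$Z_j=\int_0^1\beta_j(t)\,\mathbf k\cdot\Phi_t|_\Gamma\,dt\in H^{5/2}(\Gamma).$$

**Step 2: choice of $\varpi$.** Let $\Pi$ be the Hodge projection on $\Gamma$ onto co-closed one-forms. Its kernel consists of the exact forms. Since $d(\xi\,dZ)=d\xi\wedge dZ$ and $H^{3/2}(\Gamma)$ is an algebra, the bilinear map $(\xi,Z)\mapsto\Pi(\xi\,dZ)$ is bounded from $H^{5/2}\times H^{5/2}$ to $H^{5/2}$.

Consider the equation

$$\varpi+\Pi\Big(\varepsilon y_0|_\Gamma+\sum_{j\in I_0}\xi_j\,dZ_j+\sum_{j\in I_1}\xi_j\,d(Z_j-\bar Z_j)\Big)=0.\tag{15}$$

Its left side is smooth in $(\varepsilon,\varpi)$ and vanishes at $(0,0)$. Its derivative in $\varpi$ at that point is the identity. For small $\varepsilon$, the implicit function theorem gives a small solution $\varpi$, at which this derivative is still invertible. By (13) and (15),

$$\varepsilon y_0|_\Gamma+\sum_{j\in I_0\cup I_1}\xi_j\,dZ_j\quad\text{is exact.}\tag{16}$$

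**Step 3: smoothness.** We fix $\varepsilon$ and relabel the particles, as in [11]. Choose finitely many fields in $\mathcal X$ that span the tangent space at each point of $\Gamma$. Let $\Psi_s$ be the composition of their flows for the times $s=(s_1,s_2,\dots)$.

The map $\Phi_t\circ\Psi_s$ solves the same differential equation, with $\xi_j$ replaced by $\xi_j\circ\Psi_s$, initial position $\Psi_s$, and initial Lagrangian velocity $\varepsilon y_0\circ\Psi_s$. Hence $\Psi_s^*\varpi$ solves the equation obtained from (15) by using these initial conditions and pulling back the remaining fixed objects by $\Psi_s$. These objects are $y_0|_\Gamma$, $\theta_0$, $\chi_j$, $Y_j$, $\bar Z_j$, and the metrics defining $\mathcal H$ and $\Pi$.

All of them are smooth, and the new projection satisfies $\Pi_s=\Pi_s\Pi$. The new equation therefore depends smoothly on $s$ and on its unknown. Since $s\mapsto\Psi_s^*\varpi$ is continuous in $H^{5/2}$, uniqueness in the implicit function theorem shows that it is smooth near $s=0$. Evaluating at points of $\Gamma$, we conclude that $\varpi$ is smooth.

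The $\xi_j$ are now smooth. The usual persistence of regularity for a Lipschitz Euler flow coupled to transported scalars shows that $y$ and $\theta$ are smooth.

**Step 4: conclusion.** By (14), $\theta(0)=\varepsilon^2\theta_0$ and $\theta=0$ near $t=1$. The heat source is

$$h=(\partial_t+y\cdot\nabla)\bar f+\sum_j\beta_j'\,\xi_j\circ\Phi_t^{-1}.$$

By (12), it is compactly supported in $\omega\times(0,1)$ when $\varepsilon$ is small. Finally, $\bar f=0$ on $\Gamma$, so (5) and (16) show that $y(1)|_\Gamma$ is exact. ∎

## 7 Proof of Theorem 2

Necessity was proved in Section 3, so assume (H). It suffices to construct a smooth controlled solution on an arbitrarily short interval, with $\theta=0$ near the final time. Proposition 1, with $\theta=f$, then brings the velocity to $y_1$.

We use the following known result; see [12, Theorem 4] and the reference given there. Fix a ball $B'\Subset B_1$. For a bounded drift $w$ and a time $T_*\le1$, the Dirichlet problem

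$$\theta_t+w\cdot\nabla\theta-\kappa\Delta\theta=v1_{B'}$$

can be driven to zero in time $T_*$ by a control satisfying

$$\|v\|_{L^2}\le\exp\big(C_*(1+T_*^{-1}+\|w\|_\infty^2)\big)\,\|\theta(0)\|_{L^2}.\tag{17}$$

We first make the temperature exponentially small, so as to pay for this cost. Guerrero and Lebeau [15] use a similar balance for linear equations.

**Step 1: scaling.** We look for a solution whose velocity and temperature at time $\varepsilon t$ are $\varepsilon^{-1}y(t)$ and $\Theta(t)+\varepsilon^{-2}\bar f(t)$. Here $0\le t\le S+2$, with $S\ge1$ to be chosen, and $\bar y,\bar f$ are extended by zero. We need

$$y_t+(y\cdot\nabla)y+\nabla p=(\bar f+\varepsilon^2\Theta)\mathbf k,\qquad y(0)=\varepsilon y_0.\tag{18}$$

We also need $\Theta(0)=\theta_0$, $\Theta|_\Gamma=0$, and $\Theta_t+y\cdot\nabla\Theta=\varepsilon\kappa\Delta\Theta$ outside a compact subset of $\omega\times(0,S+2)$.

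Let $\mathcal B$ be the closed convex set of continuous functions $\Theta$ on $\overline\Omega\times[0,S+2]$ with $\sup_t|\Theta(t)|_1\le\varepsilon^{-5/4}$. For small $\varepsilon$ and $\Theta\in\mathcal B$, the Hölder theory of the Euler equations [4] gives a unique solution of (18), and

$$\sup_t|y-\bar y|_1\le C\varepsilon^{3/4}.\tag{19}$$

**Step 2: exponential absorption.** Every trajectory of $\bar y$ visits $\omega$. So there is a nonnegative $a\in C_c^\infty(\omega\times(0,1))$ such that the solution of

$$\psi_t+\bar y\cdot\nabla\psi=a,\qquad\psi(0)=0$$

satisfies $\psi(1)\ge2$. Fix $c>0$ with $c\kappa\|\nabla\psi\|_\infty^2\le1/2$. Let $\Theta^0$ solve

$$\Theta^0_t+y\cdot\nabla\Theta^0-\varepsilon\kappa\Delta\Theta^0+\frac c\varepsilon\,a\,\Theta^0=0,\qquad\Theta^0|_\Gamma=0,\qquad\Theta^0(0)=\theta_0.\tag{20}$$

The operator in (20) sends $Z=e^{c(t-\psi)/\varepsilon}$ to

$$\frac c\varepsilon\,Z\,\big(1-(y-\bar y)\cdot\nabla\psi-c\kappa|\nabla\psi|^2+\varepsilon\kappa\Delta\psi\big),$$

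which is nonnegative for small $\varepsilon$. The maximum principle gives

$$\|\Theta^0\|_\infty\le\|\theta_0\|_\infty,\qquad\|\Theta^0(1)\|_\infty\le e^{-c/\varepsilon}\|\theta_0\|_\infty.\tag{21}$$

After dilating both $x$ and $t$ by $1/\varepsilon$, equation (20) has diffusion $\kappa$ and uniformly bounded coefficients. The local $W^{2,1}_p$ estimates up to the boundary [19, Chapter IV], with large $p$, then give

$$\sup_t|\Theta^0(t)|_1\le C\varepsilon^{-1-\alpha}=C\varepsilon^{-9/8}.\tag{22}$$

**Step 3: null control.** Add to the right side of (20) a control $v$ supported in $B'\times(1,1+S)$, and call the solution $\Theta^v$. In the original variables, the control time is $\varepsilon S$. By (19), the drift during this time is $O(\varepsilon^{-1/4})$.

Fix $S\ge\max(1,4C_*/c)$. By (17) and (21), for small $\varepsilon$ there are controls with

$$\|v\|_{L^2}\le e^{-c/(2\varepsilon)},\qquad\Theta^v(1+S)=0.\tag{23}$$

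We regularize them by the cutoff argument of [14]. Take $\chi\in C_c^\infty(B_1)$ equal to $1$ near $\overline{B'}$. Take a smooth $\eta(t)$ equal to $1$ for $t\le1$ and to $0$ for $t\ge2$. Put

$$\Theta^\sharp=(1-\chi)(\Theta^v-\Theta^0)+(1-\chi+\chi\eta)\Theta^0 .$$

This function equals $\Theta^0$ for $t\le1$ and vanishes for $t\ge1+S$. It solves the homogeneous equation outside $\operatorname{supp}a\cup(\operatorname{supp}\chi\times[1,1+S])$.

The difference $\Theta^v-\Theta^0$ is $O(e^{-c/(2\varepsilon)})$ in $L^2$ and solves the homogeneous equation away from $\overline{B'}$. Local parabolic estimates lose only powers of $\varepsilon$. Together with (22), they give $\sup_t|\Theta^\sharp|_1\le C\varepsilon^{-9/8}$. Hence $\Theta^\sharp\in\mathcal B$ for small $\varepsilon$.

Fix such an $\varepsilon$. To each $\Theta\in\mathcal B$, associate the set of all $\Theta^\sharp$ given by controls satisfying (23). These sets are nonempty and convex. The same parabolic estimates place them in one compact subset of $\mathcal B$.

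The graph of this map is closed. Indeed, uniform convergence of $\Theta$ implies uniform convergence of $y$, by $L^2$ stability and (19), and the controls have weakly convergent subsequences. Kakutani's theorem in Banach spaces gives a fixed point $\Theta=\Theta^\sharp$.

**Step 4: smoothness.** Let $\mathcal P_j=C^{2j+\alpha,\,j+\alpha/2}(\overline\Omega\times[0,S+2])$. By (18) and (19), $y\in\mathcal P_0$.

Suppose that $y\in\mathcal P_j$. The data are compatible, and $a$ and $\bar f$ vanish near $t=0$. Schauder theory [19, Chapter IV] therefore gives $\Theta^0\in\mathcal P_{j+1}$. Its local version gives $(1-\chi)(\Theta^v-\Theta^0)\in\mathcal P_{j+1}$. Thus $\Theta\in\mathcal P_{j+1}$.

Conversely, suppose that $\Theta\in\mathcal P_j$ with $j\ge1$. Persistence of regularity for (18) gives $y\in L^\infty_tC^{2j,\alpha}_x$. Differentiating

$$y_t=P\big((\bar f+\varepsilon^2\Theta)\mathbf k-(y\cdot\nabla)y\big)$$

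in time, we find $\partial_t^iy\in L_t^\infty C_x^{2j-2i+1,\alpha}$ for $1\le i\le j$, and $\partial_t^{j+1}y\in L^\infty_tC_x^{0,\alpha}$. By interpolation, $y\in\mathcal P_j$.

By induction, $y$ and $\Theta$ are smooth. Undoing the scaling gives the required solution on $[0,(S+2)\varepsilon]$. ∎
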